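\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand*{\theassumption}{\Alph{assumption}}
\numberwithin{equation}{section}

\title[Nonexistence of Bi-Infinite Directed Polymers]{Nonexistence of Bi-Infinite Directed Polymers in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $(1+d)$-dimensional directed polymers built from a Gaussian random walk in a smooth Gaussian potential. We prove that under very strong disorder there is almost surely no bi-infinite polymer measure. This is the positive temperature form of Furstenberg's bigeodesic problem. The result holds in every dimension and for all directions at once. It covers all positive temperatures if $d\le 2$, and low temperatures if $d\ge3$. We derive it from a joint localization theorem: along a sequence of lengths $n$, all polymers with endpoints in a superdiffusive window are dominated, at their midpoint, by $n^{\varepsilon}$ of them.
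\end{abstract}

\maketitle

\section{Introduction}

A directed polymer is a random walk reweighted by a random space-time potential. If the potential is strong enough, the walk concentrates on a few favorable regions, see \cite{CSY03,BC20,BS20}. Bakhtin and Dow \cite{BD22} asked whether polymers with different endpoints in one potential select the same regions. They proved this {\it joint localization} in dimension $1+1$ for starting points in a bounded set. Their argument uses the order of the real line and, for the Gaussian walk, the one-sided infinite-volume measures of Bakhtin and Li \cite{BL19}.

On large scales, joint localization bears on one of the oldest questions in the subject. If long polymers share their corridors, then these corridors are sparse, and none of them should be infinite in both time directions. For first passage percolation, this is Furstenberg's question on the existence of {\it bigeodesics}, see \cite{Kes86,ADH17}. At positive temperature, one asks whether a Gibbs measure on bi-infinite paths exists. For the randomly forced Burgers equation on the circle, a bi-infinite minimizer does exist and organizes the dynamics \cite{EKMS00}. The geometry on the whole space is expected to be quite different \cite{BK18}.

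The unconditional results that we know are planar. Bi-infinite objects with prescribed directions were excluded in \cite{LN96} and, for polymers, in \cite{JR20}. Handling all directions at once is much harder. This was done for exponential last passage percolation in \cite{BHS22,BBS20} and for the inverse-gamma polymer in \cite{BS22}, using exact solvability. A solution for planar first passage percolation with general weights appears in the recent preprint \cite{OAI26}. In higher dimensions, Alexander \cite{Ale23} excluded bigeodesics under unproved hypotheses on curvature and on fluctuations, including their polynomial growth.

Our main result is that, in every dimension, Gaussian random walk polymers in a smooth Gaussian potential admit no bi-infinite Gibbs measure in the entire very strong disorder phase. To our knowledge, it is the first unconditional result of this kind beyond the plane. We use the Gaussian law of the potential and the shear invariance of the model. Lattice models, zero temperature, and the high temperature phase in $d\ge3$ are not covered.

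The plan follows a heuristic of Newman, see \cite{ADH17}. If polymers of length $n$ wander over a distance $R$, there are $(n/R)^d$ distinguishable directions. If the polymers of each direction use only a few corridors per window of size $R$, then one of these visits the origin with probability about $R^{-d}$. The product tends to zero if $R\gg\sqrt n$. Thus we need a polynomial lower bound on fluctuations, and joint localization in a window of size $R$. We obtain the first by repeatedly raising the potential along the polymer in a way that is hard to detect. For the second, we show that the transfer operator has small approximate rank. This replaces the count of disjoint geodesics in \cite{BHS22} and needs no ordering of paths.

\section{The setting and statements of main results}

Fix $d\ge1$. The following assumption is in force throughout. The inverse temperature is absorbed into the potential.

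\begin{assumption}
The fields $F_k$, $k\in\Z$, are independent, centered, stationary Gaussian fields on $\R^d$. Their covariance $\Gamma(x)=\E[F_k(0)F_k(x)]$ is smooth and nonnegative, $\Gamma(0)>0$, and $\Gamma(x)=0$ for $|x|\ge\rho$.
\end{assumption}

Let $g_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$. For integers $m<n$ and $x,y\in\R^d$, consider the following measure on paths with $X_m=x$ and $X_n=y$:
\[
\zeta^{m,n}_{x,y}(dX)=\exp\Big(\sum_{m<k<n}F_k(X_k)\Big)\prod_{k=m}^{n-1}g_1(X_{k+1}-X_k)\,dX_{m+1}\cdots dX_{n-1}.
\]
Its mass is the partition function $Z^{m,n}_{x,y}$, and $\mu^{m,n}_{x,y}=\zeta^{m,n}_{x,y}/Z^{m,n}_{x,y}$ is the polymer measure. Each $F_k$ grows at most logarithmically, so almost surely all partition functions are finite and continuous. For $d=1$, these are the Gaussian random walk polymers of \cite{BL19,BD22}, up to the sign of $F$. Put
\[
Z^n=\int Z^{0,n}_{0,y}\,dy,\qquad p=\lim_{n\to\infty}\frac1n\E\log Z^n,\qquad \lambda=\frac{\Gamma(0)}2 .
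\]
The limit exists by superadditivity, and $0\le p\le\lambda$ by Jensen's inequality. {\it Very strong disorder} means that $p<\lambda$.

\begin{definition}
A {\it bi-infinite polymer measure} is a probability measure on $(\R^d)^{\Z}$ under which, for all $m<n$, the conditional law of $(X_m,\dots,X_n)$ given $(X_k)_{k\notin(m,n)}$ is $\mu^{m,n}_{X_m,X_n}$.
\end{definition}

We assume neither an asymptotic direction nor measurable dependence on $F$.

\begin{theorem}\label{thm:main}
Suppose $p<\lambda$. Then almost surely there is no bi-infinite polymer measure.
\end{theorem}

The quantitative form is a midpoint estimate that is uniform in the endpoints.

\begin{theorem}\label{thm:midpoint}
Suppose $p<\lambda$. There is $\alpha>0$ such that almost surely, for every $A>0$, every bounded Borel set $S$, and all large $N$,
\[
\sup_{|x|,|y|\le AN}\mu^{-N,N}_{x,y}\{X_0\in S\}\le N^{-\alpha}.
\]
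\end{theorem}

The hypothesis of these theorems is checked in the following cases. The case $d=1$ is due to \cite{BD22}. The lattice analogues for $d=1,2$ are in \cite{CV06,Lac10}.

\begin{theorem}\label{thm:vsd}
If $d\le2$, then $p<\lambda$. For any $d$, we have $p<\lambda$ if $\Gamma$ is replaced by $\beta^2\Gamma$ with $\beta$ large.
\end{theorem}

Events indexed by $n$ hold {\it with overwhelming probability} if the probabilities of their complements decay faster than every power of $n$. Let $m^n_{x,y}$ be the density of $X_0$ under $\mu^{-n,n}_{x,y}$. Here is our joint localization result.

\begin{theorem}\label{thm:joint}
Suppose $p<\lambda$. There is $a>0$ with the following property. For every $\varepsilon>0$, there are $C<\infty$, integers $n_j\ge2$ with $n_j^2\le n_{j+1}\le n_j^{C}$, and radii $R_j\in[n_j^{(1+a)/2},n_j]$, such that for $(n,R)=(n_j,R_j)$, with overwhelming probability:
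\begin{enumerate}
\item[(a)] $\mu^{-n,n}_{x,y}\{|X_0-\frac{x+y}2|>R/10\}\le e^{-n^a}$ for all $|x|,|y|\le n^2$;
\item[(b)] there are at most $n^{\varepsilon}$ pairs $(x_i,y_i)$ such that
\[
m^n_{x,y}(z)\le\sum_i m^n_{x_i,y_i}(z)+e^{-n^a},\qquad |x|,|y|,|z|\le R.
\]
\end{enumerate}
\end{theorem}

Very strong disorder enters only through the next statement.

\begin{proposition}\label{prop:lower}
Suppose $p<\lambda$. There is $c_0\in(0,1/2]$ such that $\E|\log Z^N-Np|\ge N^{c_0}$ for all large $N$.
\end{proposition}

We use two known facts about Gaussian fields.

\begin{theorem}[Theorem 1 in \cite{Che23}]\label{thm:chen}
Let $\xi$ be a standard Gaussian vector, and let $\Psi$ be convex with $\E e^{s\Psi(\xi)}<\infty$ for all $s>0$. Then $s\mapsto s^{-1}\log\E e^{s\Psi(\xi)}$, extended by $\E\Psi(\xi)$ at $s=0$, is convex on $\R$.
\end{theorem}

Logarithms of our partition functions are convex Lipschitz functions of countably many Gaussian coordinates. The theorem applies to them by conditioning on finitely many coordinates and passing to the limit.

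\begin{theorem}[Kahane's inequality \cite{Kah85}]\label{thm:kahane}
Let $Y,Y'$ be continuous centered Gaussian fields on a Euclidean space, with the covariance of $Y$ pointwise at least that of $Y'$. For every finite measure $\nu$ and $s\in(0,1)$,
\[
\E\Big(\int e^{Y-\E Y^2/2}d\nu\Big)^s\le\E\Big(\int e^{Y'-\E Y'^2/2}d\nu\Big)^s.
\]
\end{theorem}

Section~\ref{sec:fluct} collects estimates on the free energy. In Section~\ref{sec:main}, we derive Theorems~\ref{thm:main} and~\ref{thm:midpoint} from Theorem~\ref{thm:joint}, which is proved in Section~\ref{sec:joint}. Proposition~\ref{prop:lower} is proved in Section~\ref{sec:lower}, using only Section~\ref{sec:elem}. Theorem~\ref{thm:vsd} is proved in Section~\ref{sec:vsd}. Positive constants $c,C$ may change from line to line.

\section{Fluctuations of the Free Energy}\label{sec:fluct}

\subsection{Elementary properties}\label{sec:elem}
Define
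\[
U^{m,n}(x,y)=\log Z^{m,n}_{x,y}-(n-m)p+\frac{|y-x|^2}{2(n-m)},
\]
and put $U_n=U^{0,n}(0,0)$ and $D_n=-\E U_n$. The shears $F_k\mapsto F_k(\cdot+b+kv)$ preserve $\Prb$, and adding an affine function to a Gaussian bridge gives a Gaussian bridge. Hence the law of the field $U^{m,n}$ is invariant under all translations of $(x,y)\in\R^{2d}$.

The function $\log Z^{m,n}_{x,y}+(|x|^2+|y|^2)/2$ is convex in each variable, and jointly convex if $n-m\ge2$, because logarithms of Laplace transforms are convex. Let $\bar F_m(z)$ be the average of $F_m$ over the unit cube centered at $z$. Restricting $X_m$ to this cube and using Jensen's inequality, we get
\begin{equation}\label{eq:junction}
\log Z^{l,n}_{x,y}\ge\log Z^{l,m}_{x,z}+\log Z^{m,n}_{z,y}+\bar F_m(z)-C,\qquad l<m<n.
\end{equation}

For $s\in(0,1]$, concavity of $t\mapsto t^s$ shows that $\E(e^{F_0(0)}Z^n)^s$ is supermultiplicative in $n$. Therefore
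\[
f(s)=\lim_{n\to\infty}\frac1n\log\E(Z^ne^{-np})^s\ge0
\]
exists, and $\E(Z^ne^{-np})^s\le e^{nf(s)}$. By Theorem~\ref{thm:chen}, $f(s)/s$, extended by $0$ at $s=0$, is convex on $[0,1]$. Thus
\begin{equation}\label{eq:fmono}
f(s)/s^2\ \text{ is nondecreasing},\qquad f(1)=\lambda-p.
\end{equation}
We have $Z^ne^{-np}=\int g_n(y)(2\pi n)^{d/2}e^{U^{0,n}(0,y)}dy$. By Jensen's inequality,
\begin{equation}\label{eq:moments}
(2\pi n)^{sd/2}\,\E e^{sU_n}\le e^{nf(s)},\qquad \frac d2\log(2\pi n)-D_n\le\E\log Z^n-np\le0.
\end{equation}

\subsection{Concentration on the scale set by $f$}
Let $M_{n,r}$ be the maximum of $U^{0,n}$ over a product of two cubes of side $r$. Its law does not depend on the positions of the cubes.

\begin{lemma}\label{lem:box}
For $1\le m\le n$, $r\ge1$, and $s\in(0,1]$,
\begin{align}
\E e^{sM_{n,r}}&\le e^{s(2D_m+Cr^2/m+C)}\,\E e^{sU_{n+2m}},\label{eq:boxup}\\
\E e^{sU_{n+2m}}&\ge c\,(m/n)^{d/2}e^{nf(s)-4sD_m}.\label{eq:boxlow}
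\end{align}
\end{lemma}

\begin{proof}
Center both cubes at $0$, and let $(x,y)$ be a maximizer, measurable with respect to $F_1,\dots,F_{n-1}$. Apply \eqref{eq:junction} at $(0,x)$ and at $(n,y)$. The other potentials are independent of $(x,y)$, so
\[
\E[U^{-m,n+m}(0,0)\mid F_1,\dots,F_{n-1}]\ge M_{n,r}-2D_m-Cr^2/m-C.
\]
Jensen's inequality gives \eqref{eq:boxup}.

For \eqref{eq:boxlow} we coarse-grain as in \cite{CV06}. Tile $\R^d$ by cubes $Q_z$, $z\in\Z^d$, of side $r=\sqrt{m/s}$. Split $Z^{jn}$ according to the cubes visited at times $n,2n,\dots,jn$, use $(\sum a_i)^s\le\sum a_i^s$, and let $j\to\infty$. This yields
\[
e^{nf(s)}\le r^{ds}\,\E e^{s\max_{Q_0}F_0}\ \E e^{sM_{n,r}}\sum_z e^{-s\,\mathrm{dist}(Q_0,Q_z)^2/2n}.
\]
The sum is at most $C(n/m)^{d/2}$. The product of the first two factors is at most $(Cr^{2d})^s\le Ce^{2sD_m}$, by \eqref{eq:moments}. It remains to apply \eqref{eq:boxup}.
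\end{proof}

\begin{definition}
A {\it gauge} with exponent $a\in(0,1/2]$ is a function $\Delta:\N\to[1,\infty)$ such that
\[
nf(1/\Delta(n))\le1,\qquad (n/m)^a\le\Delta(n)/\Delta(m)\le(n/m)^{1/2},\qquad m\le n.
\]
\end{definition}

By \eqref{eq:fmono}, $C\sqrt n$ is a gauge. In the next two statements, constants depend on the gauge only through $a$.

\begin{proposition}\label{prop:gauge}
For every gauge, $D_n\le C\Delta(n)$ and $\E e^{|U_n|/\Delta(n)}\le C$.
\end{proposition}

\begin{proof}
The function $\psi_n(s)=s^{-1}\log\E e^{sU_n}$ is convex, and $\psi_n(0)=-D_n$. Fix $K\ge3$ with $K^a\ge16$. Let $s=1/(2\Delta(n))$, so that $\psi_n(2s)\le\Delta(n)$ by \eqref{eq:moments}. For $n\ge K$ and $m=\lfloor n/K\rfloor$, \eqref{eq:boxlow} gives $\psi_n(s)\ge-4D_m-C\Delta(n)$. Hence
\[
D_n\le\psi_n(2s)-2\psi_n(s)\le8D_m+C\Delta(n).
\]
Since $\Delta(m)\le\Delta(n)/16$, the first claim follows by induction. The second follows from $\psi_n(-2s)\ge2\psi_n(0)-\psi_n(2s)\ge-C\Delta(n)$.
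\end{proof}

Let $\Omega_n$ be the event that for all $-n\le k<l\le n$ and all $x,y\in\R^d$,
\[
|U^{k,l}(x,y)|\le\Delta(l-k)\log^2(n+|x|+|y|),\qquad |F_k(x)|\le\log(n+|x|).
\]

\begin{lemma}\label{lem:confine}
For large $n$, $\Prb(\Omega_n^c)\le e^{-c\log^2n}$. If also $\Delta(n)\le n$, then on $\Omega_n$, for $-n\le k<l\le n$ and $r^2\ge(l-k)\Delta(l-k)\log^3(n+|x|+|y|)$,
\begin{equation}\label{eq:confine}
\mu^{k,l}_{x,y}\Big\{\max_t|X_t-\bar x_t|>r\Big\}\le e^{-r^2/(l-k)},
\end{equation}
where $\bar x_t$ interpolates linearly between $x$ and $y$.
\end{lemma}

\begin{proof}
The function $U^{k,l}(x,y)+(|x|^2+|y|^2)/2$ is convex. So the maximum of $|U^{k,l}|$ over a unit cube is at most $C$ times the average of $1+|U^{k,l}|$ over a concentric cube of side $3$. The first claim now follows from Proposition~\ref{prop:gauge}, the Gaussian tails of local maxima of $|F_k|$, and a union bound.

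On $\Omega_n$, the density of $X_t$ at $z=\bar x_t+u$ is at most
\begin{multline*}
\exp\Big(U^{k,t}(x,z)+F_t(z)+U^{t,l}(z,y)-U^{k,l}(x,y)-\frac{2|u|^2}{l-k}\Big)\\
\le\exp\Big(C\Delta(l-k)\log^2(n+|x|+|y|+|u|)-\frac{2|u|^2}{l-k}\Big).
\end{multline*}
For $|u|>r$, this is at most $e^{-3|u|^2/(2(l-k))}$. Integrate over $u$ and sum over $t$.
\end{proof}

\subsection{Regular scales}\label{sec:regular}
\begin{lemma}
If $p<\lambda$, there is $a\in(0,1/2)$ such that $f(s)\ge s^{1/(2a)}$ for all small $s$.
\end{lemma}

\begin{proof}
Suppose that $N$ is large and $Nf(s)\le1$. Put $\Delta(n)=s^{-1}n^{c_0/2}$ for $n\le N$ and $\Delta(n)=\Delta(N)\sqrt{n/N}$ for $n>N$. This is a gauge by \eqref{eq:fmono}. Propositions~\ref{prop:lower} and~\ref{prop:gauge}, together with \eqref{eq:moments}, give
\[
N^{c_0}\le D_N+2\E(\log Z^N-Np)_+\le Cs^{-1}N^{c_0/2}.
\]
So $N\le Cs^{-2/c_0}$. Hence $f(s)\ge cs^{2/c_0}$, and $a=c_0/5$ works.
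\end{proof}

Fix this $a$. Call a small number $\sigma>0$ {\it regular} if
\begin{equation}\label{eq:regular}
f(s)\le f(\sigma)(s/\sigma)^{1/a},\qquad \sigma\le s\le1.
\end{equation}
The function $f(s)s^{-1/a}$ is upper semicontinuous. For small $\eta$, its maximum on $[\eta,1]$ is at least $\eta^{-1/(2a)}$. A maximizer is therefore a regular number in $[\eta,C\sqrt\eta]$. For regular $\sigma$, \eqref{eq:fmono} and \eqref{eq:regular} show that
\begin{equation}\label{eq:gauge}
\Delta(n)=\sigma^{-1}\max\big\{(nf(\sigma))^a,\ (nf(\sigma))^{1/2}\big\}
\end{equation}
is a gauge with exponent $a$.

\section{Absence of Bi-Infinite Polymer Measures}\label{sec:main}

Use the gauge $C\sqrt n$. Almost surely, $\Omega_n$ holds for all large $n$. Let $Q$ be a unit cube and $v_n=(X_n-X_0)/n$. Let $n$ be large and $n<n'\le4n$. By \eqref{eq:confine}, conditionally on any values of $X_0\in Q$ and $X_{n'}$,
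\begin{equation}\label{eq:straight}
|v_n-v_{n'}|\le n^{-1/5}(1+|v_{n'}|)\quad\text{with probability at least }1-e^{-\sqrt n}.
\end{equation}
The same holds for negative times.

\begin{proof}[Proof of Theorem~\ref{thm:midpoint}]
By stationarity, we may assume that $A\in\N$ and that $S$ is the unit cube $Q$ centered at $0$. Take $(n,R)=(n_j,R_j)$ from Theorem~\ref{thm:joint} with $\varepsilon=a/2$. The random variables
\[
Y(z)=\sup_{|x-z|,|y-z|\le R/2}\mu^{-n,n}_{x,y}\{X_0\in z+Q\}\le1,\qquad z\in\Z^d,
\]
have the same law. By part (b), $\sum_{|z|\le R/2}Y(z)\le n^{a/2}+1$ with overwhelming probability. Hence $\E Y(0)\le Cn^{a/2}R^{-d}$. By shear invariance, the same bound holds if the supremum in $Y(0)$ is taken over $|x+w|,|y-w|\le R/2$, for any $w\in\R^d$.

The pairs with $|y|\le An$ and $|x+y|\le R/4$ are covered by $C(An/R)^d$ such sets. The pairs with $|x+y|>R/4$ are handled by part (a). Therefore
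\[
\E\sup_{|x|,|y|\le An}\mu^{-n,n}_{x,y}\{X_0\in Q\}\le CA^dn^{a/2}(n/R^2)^d\le CA^dn^{-a/2}.
\]
By the Borel--Cantelli lemma, almost surely, for every $A$, this supremum is at most $n_j^{-a/4}$ for large $j$.

Now let $2n_j\le N<2n_{j+1}$, $n=n_j$, and $|x|,|y|\le AN$. Apply \eqref{eq:straight} along $n,2n,4n,\dots,N$, the last ratio being in $[2,4)$, and also along the negatives of these times. Under $\mu^{-N,N}_{x,y}$, the event that $X_0\in Q$ and $\max(|X_n|,|X_{-n}|)>(2A+4)n$ then has probability at most $Ce^{-\sqrt n}$. Conditioning on $X_{\pm n}$ gives
\[
\mu^{-N,N}_{x,y}\{X_0\in Q\}\le n^{-a/4}+Ce^{-\sqrt n}.
\]
Since $n\ge(N/2)^{1/C}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $F$ for which \eqref{eq:straight} and Theorem~\ref{thm:midpoint} hold. Let $\mu$ be a bi-infinite polymer measure, and choose a unit cube $Q$ with $\mu\{X_0\in Q\}>0$. By \eqref{eq:straight} and the Borel--Cantelli lemma, $\sup_i2^{-i}|X_{\pm2^i}|<\infty$ for $\mu$-almost every path with $X_0\in Q$. So for some $A$,
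\[
\mu\{X_0\in Q,\ |X_{\pm2^i}|\le A2^i\text{ for all }i\}>0.
\]
Conditioning on $X_{\pm2^i}$ and applying Theorem~\ref{thm:midpoint}, we bound this probability by $2^{-\alpha i}$ for all large $i$. This is a contradiction.
\end{proof}

\section{Joint Localization in a Superdiffusive Window}\label{sec:joint}

\subsection{Derivation of Theorem~\ref{thm:joint} from two lemmas}
In this section, $\sigma$ is regular and tends to $0$, and $\Delta$ is the gauge \eqref{eq:gauge}. Put
\[
\Delta_*=1/\sigma,\qquad \ell_0=\lceil1/f(\sigma)\rceil,\qquad L=\log\ell_0,\qquad q=\lceil L^8\rceil.
\]
Then $\ell_0^{2a}/2\le\Delta_*\le C\sqrt{\ell_0}$. The {\it overlap} of paths $X^1,\dots,X^q$ on $[0,\ell]$ is
\[
O=\sum_{i<j}\sum_{0<t<\ell}\Gamma(X^i_t-X^j_t).
\]
For $\mathbf x,\mathbf y\in(\R^d)^q$, let
\[
P(\mathbf x,\mathbf y)=e^{-q\ell p}\int e^{-O}\prod_{i=1}^q\zeta^{0,\ell}_{x_i,y_i}(dX^i).
\]
The first lemma says that $q$ nearby paths that avoid each other lose free energy.

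\begin{lemma}\label{lem:group}
There are an integer $\ell\in[\ell_0/2,C\ell_0L^5]$ and $r\ge L^{-C}\sqrt{\ell\Delta_*}$ such that for any two cubes $Q,Q'$ of side $r$,
\[
\Prb\Big\{\sup_{\mathbf x\in Q^q,\ \mathbf y\in (Q')^q}P(\mathbf x,\mathbf y)>e^{-cq\Delta_*}\Big\}\le e^{-cL^2}.
\]
\end{lemma}

Given $\varepsilon\in(0,1)$, take this $\ell$ and define
\[
K=\lceil\ell^{\varepsilon/(8d+3)}\rceil,\qquad n=K\ell,\qquad R=(K^{2/3}n\Delta_*)^{1/2},\qquad k=K^{4d+1}.
\]
For small $\sigma$, we have $k^2\le n^\varepsilon$, $\Delta_*\ge n^a$, and $n^{(1+a)/2}\le R\le n$. Also, $\Delta(2n)\le CK^{1/2}L^{5/2}\Delta_*$. Hence, on $\Omega_n$, for distinct $l<l'$ in $\{-n,0,n\}$,
\begin{equation}\label{eq:range}
|\log Z^{l,l'}_{x,y}-(l'-l)p|\le CK^{2/3}\Delta_*,\qquad |x|,|y|\le R.
\end{equation}

\begin{lemma}\label{lem:det}
With overwhelming probability, for all $x_1,\dots,x_k,y_1,\dots,y_k$ of norm at most $R$,
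\[
\big|\det\big[e^{-np}Z^{0,n}_{x_i,y_j}\big]_{i,j\le k}\big|\le\exp(-kK^{3/4}\Delta_*).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
Every interval $[\eta,C\sqrt\eta]$ contains a regular number, and $\log n$ is comparable to $\log(1/\sigma)$. So we can select values $n_j$ of $n$ with the required spacing. Part (a) follows from \eqref{eq:confine}.

For part (b), we use the maximal volume principle, see \cite{GT01}. Let $V_j$ be the largest absolute value of a $j\times j$ minor of the kernel $e^{-np}Z^{0,n}$ on the ball of radius $R$, with $V_0=1$. Put $\eta=\exp(-K^{3/4}\Delta_*)$. By Lemma~\ref{lem:det}, there is $j<k$ with $V_j>0$ and $V_{j+1}\le\eta V_j$. The Schur complement of a maximizing $j\times j$ submatrix is a ratio of a minor of size $j+1$ to $\pm V_j$. Thus the kernel is uniformly within $\eta$ of a continuous kernel of rank $j$. The same argument applies to $e^{-np}Z^{-n,0}$.

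We have $m^n_{x,y}(z)=Z^{-n,0}_{x,z}e^{F_0(z)}Z^{0,n}_{z,y}/Z^{-n,n}_{x,y}$. Replacing the two kernels in the numerator by their approximations, we obtain functions $\tilde m_{x,y}$ of $z$ that span a space of dimension at most $k^2$. By \eqref{eq:range}, $|m^n_{x,y}-\tilde m_{x,y}|\le\sqrt\eta$ on the ball. Among the $\tilde m_{x,y}$, choose a basis $(\tilde m_{x_i,y_i})$ of this space with the largest determinant in absolute value. By Cramer's rule, every $\tilde m_{x,y}$ has coefficients in $[-1,1]$ in this basis. Consequently,
\[
m^n_{x,y}(z)\le\sum_im^n_{x_i,y_i}(z)+(k^2+1)\sqrt\eta,\qquad |x|,|y|,|z|\le R,
\]
and the last term is at most $e^{-n^a}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:group}}
We first find an integer $\ell'\in[\ell_0,C\ell_0L^5]$ with
\begin{equation}\label{eq:deficit}
D_{\ell'}\ge c\Delta_*.
\end{equation}
Comparisons of this kind between random and nonrandom fluctuations appear in \cite{ADH15}.

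Let $T=K_0\ell_0$, where $K_0$ is a large constant. Apply \eqref{eq:boxlow} with $m=\ell_0$ and $s=\sigma$. Since $D_m\le C\Delta_*$, we get $\E e^{\sigma U_T}\ge cK_0^{-d/2}e^{K_0}\ge2e^3$. By \eqref{eq:moments} and \eqref{eq:regular}, $\E e^{2\sigma U_T}\le C$. The Paley--Zygmund inequality gives $\Prb\{U_T\ge3\Delta_*\}\ge c$. Since $\E U_T\le0$ and $\E U_T^2\le C\Delta_*^2$, we also have $\Prb\{U_T\le\Delta_*\}\ge c$.

Fix $z$ with $|z|=3L^2\sqrt{T\Delta_*}$, and let $U'=U^{0,T}(z,z)$. Restrict the paths defining $U_T$ and $U'$ to the balls of radius $|z|/3$ around $0$ and $z$, respectively. The restricted quantities are independent. By \eqref{eq:confine}, they differ from $U_T$ and $U'$ by at most $1$ on $\Omega_T$. Hence $\Prb\{U_T-U'\ge\Delta_*\}\ge c$, and so $\E\max(U_T,U')\ge-D_T+c\Delta_*$.

Let $T'=T\lceil L^5\rceil$. Join $(-T',0)$ to $(T+T',0)$ through the better of the two locations, using \eqref{eq:junction} as in the proof of \eqref{eq:boxup}. We obtain
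\[
0\ge-D_{T+2T'}\ge-D_T+c\Delta_*-2D_{T'}-|z|^2/T'-C.
\]
Since $|z|^2/T'\le9\Delta_*/L$, \eqref{eq:deficit} holds with $\ell'=T$ or $\ell'=T'$.

Next, set
\[
m=\lceil\ell_0L^{-1/a}\rceil,\qquad \ell=\ell'-2m,\qquad r+1=\sqrt{m\Delta_*/L},\qquad s=\frac1{\Delta_*L^6}.
\]
Then $D_m\le C\Delta_*/L$ and $\Delta(\ell')\le CL^{5/2}\Delta_*$. Convexity of $\psi_{\ell'}$ on $[0,1/\Delta(\ell')]$ gives
\[
\psi_{\ell'}(s)\le-D_{\ell'}+Cs\Delta(\ell')^2\le-c\Delta_*.
\]
By \eqref{eq:boxup}, $\E e^{sM_{\ell,r+1}}\le e^{-cs\Delta_*}$.

Let $\hat Q,\hat Q'$ be the cubes of side $r+1$ concentric with $Q,Q'$. The function $\log P+(|\mathbf x|^2+|\mathbf y|^2)/2$ is convex. So the supremum in the lemma is at most $e^{Cq}\bar P$, where $\bar P$ is the integral of $P$ over $\hat Q^q\times(\hat Q')^q$.

The field $\sum_i\sum_tF_t(X^i_t)$, indexed by $q$-tuples of paths, has variance $q(\ell-1)\Gamma(0)+2O$. Since $\Gamma\ge0$, its covariance can only decrease if each path is given its own independent copy of $F$. By Theorem~\ref{thm:kahane},
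\[
\E\bar P^s\le\Big[\E\Big(\int_{\hat Q\times\hat Q'}e^{-\ell p}Z^{0,\ell}_{x,y}\,dx\,dy\Big)^s\Big]^q\le\big[(r+1)^{2ds}\,\E e^{sM_{\ell,r+1}}\big]^q\le e^{-cqs\Delta_*}.
\]
Since $qs\Delta_*\ge L^2$, Markov's inequality completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:det}}
Let $R'=K^2\sqrt{\ell\Delta_*}$, and cover the ball of radius $R'$ by cubes of side $r$. There are at most $K^{4d}L^C$ pairs of such cubes. We work on the event that $\Omega_n$ holds and that the bound of Lemma~\ref{lem:group} holds for all these pairs in each of the $K$ time blocks $[j\ell,(j+1)\ell]$. This event has overwhelming probability.

We will see that paths that meet often cancel in the determinant, as in \cite{KM59}, while many paths that seldom meet have small weight, as in \cite{BGHH22}.

\smallskip
{\it Cancellation.} Using $g_1=g_{1/2}*g_{1/2}$, give each path a position at the half-integer times, where there is no potential. By the Cauchy--Binet formula, $\det[Z^{0,n}_{x_i,y_j}]$ is an integral over $k$-point sets, one for each intermediate time. The integrand is the product of the potential factors and of one determinant of $g_{1/2}$ for each half-step.

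At each integer time $t\in(0,n)$, choose a maximal matching of the $k$ points into pairs at distance at most $\rho$, as a measurable function of the set of points. Expand the two determinants adjacent to time $t$. Group together the terms that differ by transpositions of matched pairs. In each group, a matched pair contributes the product of an incoming and an outgoing $2\times2$ determinant.

This product has four terms. In a given term, let $w_-,w,w_+$ be the differences between the two paths at times $t-\frac12,t,t+\frac12$. The largest term has $w_-\cdot w\ge0$ and $w\cdot w_+\ge0$. The absolute value of the product equals this term times
\[
(1-e^{-2w_-\cdot w})(1-e^{-2w\cdot w_+})\le1-e^{-2|w\cdot(w_-+w_+)|}.
\]
Adding the other three terms, each with its own factor of this form, we conclude that
\begin{equation}\label{eq:cancel}
\big|\det[e^{-np}Z^{0,n}_{x_i,y_j}]\big|\le\sum_{\pi}\int\prod\big(1-e^{-2|w\cdot(w_-+w_+)|}\big)\prod_{i=1}^ke^{-np}\zeta^{0,n}_{x_i,y_{\pi(i)}}(dX^i).
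\end{equation}
Here $\pi$ runs over permutations, and the first product is over all times and matched pairs. Let $\mathsf M$ be the number of pairs $(t,i)$ such that $X^i_t$ is matched. We split the integral according to whether $\mathsf M\ge kK^{7/8}\Delta_*$.

\smallskip
{\it Many meetings.} Call an integer time $t$ a {\it kink} of a path $X$ if
\[
\big|X_t-\tfrac12(X_{t-1/2}+X_{t+1/2})\big|>S:=(\log n)^{2/3}.
\]
If neither path of a matched pair has a kink at $t$, then $|w_-+w_+|\le2\rho+4S$. The factor of the pair in \eqref{eq:cancel} is then at most $e^{-2\vartheta}$, where $\vartheta=\frac12e^{-4\rho(\rho+2S)}=n^{-o(1)}$. Hence the first product in \eqref{eq:cancel} is at most $e^{-\vartheta\mathsf M}\prod_i2^{\mathsf k(X^i)}$, where $\mathsf k$ is the number of kinks.

We claim that $\int2^{\mathsf k}d\mu^{0,n}_{x,y}\le3$ for $|x|,|y|\le R$. By \eqref{eq:confine} and Gaussian tails, all half-integer positions have norm at most $n^2$, outside an event of probability $e^{-cn^3}\le2^{-n}$. Given such positions, the $X_t$ are independent. The density of $X_t$ is proportional to $e^{F_t(z)-2|z-b_t|^2}$, where $b_t$ is the average of the two neighboring positions. On $\Omega_n$, each kink therefore has conditional probability at most $n^Ce^{-S^2}\le n^{-2}$. The claim follows.

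By \eqref{eq:range}, the contribution of $\{\mathsf M\ge kK^{7/8}\Delta_*\}$ to \eqref{eq:cancel} is at most
\[
k!\,3^k\exp\big(-k\Delta_*(\vartheta K^{7/8}-CK^{2/3})\big)\le\tfrac12\exp(-kK^{3/4}\Delta_*),
\]
because $K$ and $\Delta_*$ are at least positive powers of $n$.

\smallskip
{\it Few meetings.} Bound the first product in \eqref{eq:cancel} by $1$. Call $(X_{j\ell})_{0\le j\le K}$ the {\it skeleton} of a path. Fix $\pi$ and the set of paths whose skeleton stays in the ball of radius $R'$. There are at most $k!\,2^k$ choices. Let $k'$ be the size of this set. By \eqref{eq:confine} and \eqref{eq:range}, each of the other paths has total weight at most $e^{-K\Delta_*}$.

Fix the skeletons of the $k'$ paths. In each block, sort these paths by the pair of cubes containing their endpoints, and split each class into groups of $q$. At most $qK^{4d}L^C$ paths are left over per block. Let $O'$ be the sum of the overlaps of all groups in all blocks. The matchings are maximal, so of any two paths within distance $\rho$, at least one is matched. Thus $O'\le\Gamma(0)q\mathsf M$, and
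\[
\mathbf 1\{\mathsf M<kK^{7/8}\Delta_*\}\le\exp\big(\Gamma(0)qkK^{7/8}\Delta_*-O'\big).
\]
With this bound, the integral factorizes over blocks and groups. A group contributes at most $e^{-cq\Delta_*}$. On $\Omega_n$, a leftover path contributes at most $e^{L^5\Delta_*}$. The potential at a skeleton point and the integration over this point contribute at most $n^C$. Since $qK^{4d}L^C=o(k)$, the total is at most
\[
k!\,2^k\exp\big(-(k-k')K\Delta_*-ck'K\Delta_*+o(kK\Delta_*)\big)\le\tfrac12\exp(-kK^{3/4}\Delta_*).
\]
This proves the lemma. \qed

\section{A Lower Bound on Fluctuations}\label{sec:lower}

Here we prove Proposition~\ref{prop:lower}. The notation of Section~\ref{sec:joint} is no longer used.

Fix a large $N$ and write $Z=Z^N$. A {\it configuration} $\omega=(F,X)$ consists of $F_1,\dots,F_{N-1}$ and a path with $X_0=0$. Under $\QQ$, we sample $F$, and then sample $X$ from $Z^{-1}\int\zeta^{0,N}_{0,y}dy$. Expectations refer to $\QQ$ and to any auxiliary randomness. Let $\Fc_t=\sigma(F_k:k\le t)$ and $\Hc_t=\sigma(F_k,X_k:k\le t)$. We write $\avg_t$ for $N^{-1}\sum_t$, omitting terms that involve $X_k$ with $k\notin[0,N)$.

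Let $r_{t,T}$ be the density of $X_t$ given $\Fc_T$, and let $r_t=r_{t,N}$. Let $q^{t,b}_y$ be the density of $X_t$ under $\mu^{0,b}_{0,y}$. Put $I=\lfloor\frac12\log_2N\rfloor$.

\subsection{Entropy estimates}
Let $\QQ^*$ have density $Ze^{-(N-1)\lambda}$ with respect to $\QQ$. Under $\QQ^*$, $X$ is a Gaussian random walk. Given $X$, the fields $F_t(X_t+\cdot)-\Gamma$ are independent copies of $F_0$. The relative entropy of $\QQ$ with respect to $\QQ^*$ is at most $\lambda N$. The entropy inequality therefore gives
\begin{equation}\label{eq:local}
\avg_t\E\big[|X_t-X_{t-1}|^2+o_t\big]\le C,\qquad o_t:=\max_{|z-X_t|\le2}|F_t(z)|.
\end{equation}

Let $q$ be the density of the position at time $t$, given $F$ and arbitrary values of any set of other positions. Then $\log q(z)-F_t(z)+|z|^2$ is convex. Comparing a convex function with its average over a unit ball, and then reflecting through $X_t$, we get
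\begin{equation}\label{eq:harnack}
c\,q(X_t)^2e^{-6o_t}\le q(z)\le Ce^{2o_t},\qquad |z-X_t|\le1.
\end{equation}

Let $H$ denote differential entropy, and put $h(t,T)=H(X_t\mid\Fc_T)$. By \eqref{eq:local} and \eqref{eq:harnack}, the entropy of $X_t$ given any potentials and any other positions lies between $-C-2\E o_t$ and $C\log N$. So shifting $t$ by $O(\sqrt N)$ changes averages of such entropies by $O(1)$. The Gaussian law maximizes entropy for a given variance, so $\avg_tH(X_{t+u}\mid X_t)\le C\log2u$. By the chain rule,
\[
h(t+u,t+u)-h(t,t+u)=H(X_{t+u}\mid X_t,\Fc_{t+u})-H(X_t\mid X_{t+u},\Fc_{t+u}).
\]
It follows that the nondecreasing function
\begin{equation}\label{eq:info}
\mathcal I(u):=\avg_t[h(t,t)-h(t,t+u)]\quad\text{satisfies}\quad\mathcal I(u)\le C\log2u,\quad 1\le u\le4\sqrt N.
\end{equation}
The mutual information between $(X_t,X_{t+u})$ and $(F_k)_{t<k<t+u}$ is at most
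\[
h(t,t)-h(t,t+u)+H(X_{t+u}\mid X_t)-H(X_{t+u}\mid X_t,\Fc_{t+u}).
\]
So its average over $t$ is also at most $C\log2u$.

The next lemma is a version, for interior times, of the pure atomicity theorems of \cite{BC20,BS20}. For $b>t$, let $\mathrm{Reg}(t,b)$ be the event that $F_t(X_t)\le1/\kappa$ and that, on the unit ball around $X_t$, we have $q^{t,b}_{X_b}\ge\kappa$ and $\sup_yq^{t,b}_y\le1/\kappa$.

\begin{lemma}\label{lem:atoms}
For every $\delta>0$, there is $\kappa=\kappa(\delta)\in(0,1)$ such that for large $N$,
\[
\avg_t\QQ\{r_t(X_t)\notin[\kappa,1/\kappa]\}\le\delta,\qquad\avg_t\ \sup_{b>t}\QQ\big(\mathrm{Reg}(t,b)^c\big)\le\delta.
\]
\end{lemma}

\begin{proof}
We have $\QQ\{q^{t,b}_{X_b}(X_t)\le\delta r_t(X_t)\}\le\delta$. In view of \eqref{eq:local} and \eqref{eq:harnack}, it suffices to bound $r_t(X_t)$ from below, outside an event of average probability $O(\delta)$.

Let $W(x,y)=Z^{t,t+u}_{x,y}e^{-(u-1)\lambda}/g_u(y-x)$, so that $\E W(x,y)=1$. By \eqref{eq:fmono} and \eqref{eq:moments}, $\E W(x,y)^{1/2}\le Ce^{-u(\lambda-p)/4}$. The mutual information bound and the entropy inequality give
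\[
\avg_t\QQ\{W(X_t,X_{t+u})\ge1/2\}\le Cu^{-1}\log2u.
\]
Fix $u$ so that this is at most $\delta$. Then fix $A$ with $\avg_t\QQ\{|X_{t+u}-X_t|>A\}\le\delta$.

Given $F$, the law of $(X_t,X_{t+u})$ is $Wd\pi/\pi(W)$, where $\pi$ is a random probability measure independent of $W$. Tile $\R^d$ by unit cubes. Call a cube {\it heavy} if the first marginal of $\pi$ gives it mass more than $\eta$. Let $D$ be the set of $(x,y)$ with $|y-x|\le A$ and $x$ in no heavy cube, and let $S=\pi(W\mathbf 1_D)$.

On $D\times D$, the covariance of $W(x,y)$ and $W(x',y')$ is bounded, and it tends to $0$ uniformly as $|x-x'|\to\infty$. Hence $\E|S-\pi(D)|^2\to0$ as $\eta\to0$, uniformly in $t$ and $N$. From $S\le\pi(W\mathbf 1_{\{W\ge1/2\}})+\pi(D)/2$, we get
\[
S\le2\pi(W\mathbf 1_{\{W\ge1/2\}})+|S-\pi(D)|.
\]
Divide by $\pi(W)$, and note that $\E\pi(W)^{-2}\le\E W(0,0)^{-2}<\infty$. For small $\eta$, this gives $\avg_t\QQ\{(X_t,X_{t+u})\in D\}\le3\delta$. Thus $X_t$ lies in a heavy cube, except with average probability $4\delta+o(1)$. The heavy cubes are determined by $F$ and have total volume at most $1/\eta$. Therefore $\avg_t\QQ\{r_t(X_t)<\delta\eta\}\le5\delta+o(1)$.
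\end{proof}

By \eqref{eq:info}, the information gained on a typical dyadic scale is bounded. Entropy increments are used in a similar spirit in \cite{BDKY15}.

\begin{lemma}\label{lem:scale}
For every $\delta>0$, there is $A=A(\delta)$ such that for large $N$, at least half of the indices $i\in[1,I]$ satisfy, with $u=2^i$,
\[
\avg_t\QQ\big\{|\log r_{t+u,t+2u}(X_{t+u})-\log r_{t-u,t}(X_{t-u})|>A\big\}\le\delta.
\]
\end{lemma}

\begin{proof}
Put $j(t,T)=\log(r_t(X_t)/r_{t,T}(X_t))$, so that $\E j(t,T)=h(t,T)-h(t,N)$. Let
\[
Y_1=j(t+u,t+2u)-j(t-u,t+2u),\qquad Y_2=j(t-u,t)-j(t-u,t+2u).
\]
Clearly $\E e^{-Y_2}=1$. The law of $X_{t-u}$ given $X_{t+u}$ and $F$ depends on $F$ only through $\Fc_{t+u}$. So $e^{Y_1}$ is the ratio of the densities of $X_{t+u}$ given $(X_{t-u},F)$ and given $(X_{t-u},\Fc_{t+2u})$. Hence $\E e^{-Y_1}=1$ as well. For $l=1,2$, it follows that
\[
\avg_t\E|Y_l|\le2+\avg_t\E Y_l\le\mathcal I(4u)-\mathcal I(u)+C.
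\]
By \eqref{eq:info}, the right-hand sides sum over $i\le I$ to at most $CI$. So at least half of them are at most $2C$. The difference in the lemma equals $Y_2-Y_1+\log r_{t+u}(X_{t+u})-\log r_{t-u}(X_{t-u})$, and Lemma~\ref{lem:atoms} controls the last two terms.
\end{proof}

\subsection{Boosts}
\begin{definition}
A {\it boost} at time $t$ with horizon $T$ is a randomized rule $\omega\mapsto(\omega',G)$ that uses only the information in $\Hc_T$. It adds bounded nonnegative continuous functions to $F_k$, $t<k\le T$, and changes nothing else. The number $G\ge1$ must satisfy $Z^{0,T+1}_{0,y}(\omega')\le GZ^{0,T+1}_{0,y}(\omega)$ for all $y$. The boost is {\it admissible} if
\begin{equation}\label{eq:admissible}
\E\Big[G\,\frac{Z(\omega)}{Z(\omega')}\,\phi(\omega')\Big]\le B\,\E\phi(\omega)\qquad\text{for all measurable }\phi\ge0.
\end{equation}
It has {\it level} $\nu$, where $\nu\ge0$ is an $\Hc_t$-measurable integer, if
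\[
\QQ\{\log G\ge2^\nu-1\mid\Hc_t\}\ge1/20.
\]
\end{definition}

The constant $B\ge1$ is fixed below. The bound by $G$ propagates to all later times. So the horizon may be increased, and $GZ(\omega)/Z(\omega')\ge1$. In particular, for an admissible boost, the law of $\omega'$ has density at most $B$ with respect to $\QQ$. Doing nothing, with $G=1$, is admissible and has level $0$. Choosing between two admissible boosts according to an event in $\Hc_t$ gives an admissible boost, because such an event is not affected by either of them.

The {\it bump} at time $\tau$ adds $\theta\Gamma(\cdot-X_\tau)$ to $F_\tau$ if $F_\tau(X_\tau)\le1/\kappa$, and does nothing otherwise. Under $\QQ^*$, this addition is a Cameron--Martin shift whose density is bounded on its image. It multiplies $Z$ by at most $e^{\theta\Gamma(0)}$. Hence the image of $\QQ$ under the bump has density at most $B'=B'(\theta,\kappa)$. We take $B'\ge B$.

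\smallskip
{\it Constants.} They are chosen in the following order, independently of $N$. Let $\delta=10^{-3}$, and take an integer $J$ with $J/160\ge3+\sqrt{J/\delta}$. Let $\kappa=\kappa(\delta)$, $A=A(\delta)$, and
\[
B=1+2(\kappa^{-4}+1)e^{2A},\qquad\kappa'=\kappa(\delta B^{-J}),\qquad M=\frac{B^J}{\delta\kappa\kappa'}.
\]
We have $\Gamma_1:=\max_{|z|\ge1}\Gamma(z)<\Gamma(0)$, since otherwise $\Gamma$ would be periodic. So we can choose $\theta$ with
\begin{equation}\label{eq:theta}
\kappa V\ge eMe^{\theta\Gamma_1},\qquad V:=\int_{|z|\le1}e^{\theta\Gamma(z)}dz.
\end{equation}
Finally, let $L\ge4$ be a large integer.

\smallskip
{\it Construction.} For each stage $i\le I$ and each time $t$, we define an admissible boost with horizon $t+2^{i+1}$ and level $\nu_i(t)$. If $i\le L$ or $t\notin(\sqrt N,N-3\sqrt N)$, it does nothing, and $\nu_i(t)=0$. Otherwise, put
\[
u=2^i,\qquad b=t+u,\qquad T=t+2u,\qquad\Jc=\sigma(\Fc_T,X_1,\dots,X_b).
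\]
Start with $\omega_0=\omega$. For $l=1,\dots,J$, choose an independent uniform time in $(t,t+u/2]$, and apply its boost of stage $i-L$ to $\omega_{l-1}$. Call the result $(\omega_l,G_l)$. Then apply the bump to $\omega_J$ at an independent uniform time $\tau\in[t+3u/4,b)$, and call the result $\omega^\sharp$. All horizons used in the first $J$ steps are less than $\tau$. Define
\[
\beta^\sharp(y)=\frac{Z^{0,b}_{0,y}(\omega^\sharp)}{Z^{0,b}_{0,y}(\omega)},\qquad G^\sharp=\sup_y\beta^\sharp(y),\qquad
\Xi=\frac{G^\sharp}{\beta^\sharp(X_b)}\cdot\frac{r_{b,T}(X_b)(\omega^\sharp)}{r_{b,T}(X_b)(\omega)}.
\]
Let $\Phi$ be the density of the law of $\omega^\sharp$ with respect to $\QQ$, both restricted to $\Jc$. The {\it candidate} boost outputs $(\omega^\sharp,G^\sharp)$ if
\begin{equation}\label{eq:accept}
\Xi\le(B-1)/2\qquad\text{and}\qquad\Phi(\omega^\sharp)\le2,
\end{equation}
and it outputs $(\omega,1)$ otherwise. It reads and changes only $\Jc$-measurable data.

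The candidate is admissible. Indeed, given $\Jc$, the potentials after time $T$ have density $w=r_b(X_b)/r_{b,T}(X_b)$ with respect to $\Prb$. Given also these potentials, the law of the path after time $b$ is the same for $\omega$ and $\omega^\sharp$. Moreover,
\[
G^\sharp\,\frac{Z(\omega)}{Z(\omega^\sharp)}\,w(\omega)=\Xi\,w(\omega^\sharp).
\]
So the contribution of the event \eqref{eq:accept} to the left-hand side of \eqref{eq:admissible} equals
\[
\E\big[\mathbf 1_{\eqref{eq:accept}}\ \Xi\ \E[\phi\mid\Jc](\omega^\sharp)\big]\le(B-1)\E\phi.
\]
The complement contributes at most $\E\phi$.

We adopt the candidate on the $\Hc_t$-measurable event where it satisfies the condition for level $\nu_{i-1}(t)+1$, and there we set $\nu_i(t)=\nu_{i-1}(t)+1$. Elsewhere we keep the boost and the level of stage $i-1$. Let $p_i=\avg_t\QQ\{\nu_i(t)\ne\nu_{i-1}(t)\}$.

\begin{lemma}\label{lem:progress}
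There is $c>0$ such that $\sum_{i\le I}p_i\ge cI$ for all large $N$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Since $\nu_I\le I$, Lemma~\ref{lem:progress} gives a time $t$ with $\QQ\{\nu_I(t)\ge cI/2\}\ge c/2$. For its boost, $\log G\ge2^{cI/2}-1$ with probability at least $c/40$. By \eqref{eq:admissible}, $GZ(\omega)/Z(\omega')$ has mean at most $B$. Hence, for some $c'>0$, we have $\log Z(\omega')-\log Z(\omega)\ge N^{c'}$ with probability at least $c/80$. The law of $\omega'$ has density at most $B$, so
\[
(1+B)\,\E|\log Z-Np|\ge cN^{c'}/80.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:progress}}
Suppose that $\sum_ip_i=o(I)$ along a sequence of values of $N$.

\smallskip
{\it Step 1: choice of a stage.} For $i>L$, write $u=2^i$, $u_0=2^{i-L+1}$, and $\nu=\nu_{i-L}$. We claim that each of the following nonnegative quantities has sum $o(I)$ over $i$.
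\begin{enumerate}
\item[(a)] $p_{i-L+1}+\dots+p_i$.
\item[(b)] $\avg_\tau\big(\|\E[\varphi_\tau\mid\Hc_{\tau+2u}]\|_2^2-\|\E[\varphi_\tau\mid\Hc_{\tau+u_0}]\|_2^2\big)$. Here $\varphi_\tau$ is the density of the image of $\QQ$ under the boost of stage $i-L$ at time $\tau$, or under the bump at time $\tau$.
\item[(c)] The mean square of the total variation distance between the empirical distributions of $\nu$ on $(t,t+u/4]$ and on $(t+u/4,t+u/2]$, averaged over $t$ modulo $N$.
\end{enumerate}
This is clear for (a). For (b), let $a_j(k)=\avg_\tau\|\E[\varphi_\tau\mid\Hc_{\tau+2^k}]\|_2^2$ for the boosts of stage $j$. Then $0\le a_j(k)\le B^2$ and $|a_j(k)-a_{j-1}(k)|\le B^2p_j$. So, up to $B^2$ times (a), the quantity (b) equals $a_i(i+1)-a_{i-L}(i-L+1)$. These differences telescope to at most $LB^2$. For bumps, the sum telescopes directly.

For (c), let $e_j(k)\le\log(I+1)$ be the mean Shannon entropy of the empirical distribution of $\nu_j$ on $(t,t+2^k]$. By Pinsker's inequality, (c) is at most $2(e_{i-L}(i-1)-e_{i-L}(i-2))$. Since $\nu_j-\nu_{j-1}\in\{0,1\}$, the difference $|e_j(k)-e_{j-1}(k)|$ is at most the binary entropy of $p_j$. These errors sum to $o(I)$ by concavity, and the rest telescopes. The claim is proved.

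We can therefore fix $i=i(N)>L$ that satisfies Lemma~\ref{lem:scale} and for which (a), (b), and (c) tend to $0$. We will show that $p_i\ge1/20$, contradicting (a). From now on, $t$ is uniformly random, and all probabilities include the average over $t$.

\smallskip
{\it Step 2: the modifications are nearly invisible on $\Jc$.} Since $\E[\varphi_\tau\mid\Hc_{\tau-1}]=1$, the variables $\E[\varphi_\tau\mid\Hc_{\tau+u_0}]-1$ are orthogonal for times more than $u_0$ apart. Their average over either of the two time windows in the construction has $L^2$ norm at most $CB'2^{-L/2}$. By (b), replacing $\Hc_{\tau+u_0}$ with $\Hc_T$ changes this norm by $o(1)$. So each of the $J+1$ steps, applied to $\QQ$, moves it by at most $CB'2^{-L/2}+o(1)$ in total variation on $\Jc\subset\Hc_T$.

The steps are Markov kernels on $\Jc$-measurable data, so they do not increase this distance. If $L$ is large enough, it follows that
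\begin{equation}\label{eq:invisible}
\text{the laws of }\omega_0,\dots,\omega_J,\omega^\sharp\text{ on }\Jc\text{ are within }\delta/(2J)\text{ of }\QQ.
\end{equation}
In particular, $\Phi(\omega^\sharp)\le2$ except with probability $\delta$. The quantity $r_{t-u,t}(X_{t-u})$ is the same for $\omega$ and $\omega^\sharp$. By \eqref{eq:invisible} and Lemma~\ref{lem:scale}, except with probability $3\delta$,
\begin{equation}\label{eq:rratio}
r_{b,T}(X_b)(\omega^\sharp)\le e^{2A}\,r_{b,T}(X_b)(\omega).
\end{equation}

\smallskip
{\it Step 3: two of the boosts succeed.} Let $Y(\omega)$ be the fraction of times $t'\in(t,t+u/2]$ with $\nu(t')\ge\nu(t)$. If $t_1,t_2$ are independent and uniform in the two windows of (c), then $\nu(t_2)\ge\nu(t_1)$ with probability at least $1/2-o(1)$. Here $t_1$ is uniform modulo $N$ and independent of $t_2-t_1$. The law of $t_2-t_1$ is at most twice the uniform law on $\{1,\dots,u/2\}$. Hence $\E Y\ge1/4-o(1)$.

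Call one of the first $J$ steps a {\it hit} if it selects a time $t'$ with $\nu(t')\ge\nu(t)$ and outputs $\log G\ge2^{\nu(t')}-1$. Let $S(\omega)$ be the probability of a hit when the step is applied to $\omega$. The probability, given $\omega$, that the boost at $t'$ outputs such a $G$ is $\Hc_{t'+u_0}$-measurable. Its conditional mean given $\Hc_{t'}$ is at least $1/20$. Orthogonality as in Step 2 gives
\[
\E(Y/20-S)_+\le C2^{-L/2}\le\delta/(2J).
\]
Both $Y$ and $S$ are $\Jc$-measurable, and no step changes $\nu(t)$. By \eqref{eq:invisible}, $\sum_{l<J}Y(\omega_l)\ge J/8$ with probability at least $1/7-3\delta$. Also by \eqref{eq:invisible},
\[
\sum_{l<J}S(\omega_l)\ge\frac1{20}\sum_{l<J}Y(\omega_l)-1
\]
except with probability $\delta$. The number of hits differs from $\sum_{l<J}S(\omega_l)$ by a martingale with variance at most $J$. By the choice of $J$, there are at least two hits with probability at least $1/7-5\delta$. In that case,
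\begin{equation}\label{eq:hits}
\log(G_1\cdots G_J)\ge2^{\nu(t)+1}-2.
\end{equation}

\smallskip
{\it Step 4: the bump concentrates the gain on the path.} Let
\[
\beta_k(z)=Z^{0,k}_{0,z}(\omega_J)/Z^{0,k}_{0,z}(\omega),\qquad
\beta=\beta_b(X_b)=\frac{Z(\omega_J)}{Z(\omega)}\cdot\frac{r_b(X_b)(\omega_J)}{r_b(X_b)(\omega)}.
\]
Iterating \eqref{eq:admissible}, we see that $G_1\cdots G_JZ(\omega)/Z(\omega_J)$ has mean at most $B^J$, and that the law of $\omega_J$ has density at most $B^J$. By Markov's inequality and Lemma~\ref{lem:atoms}, except with probability $3\delta$,
\[
\sup_z\beta_\tau(z)\le G_1\cdots G_J\le M\beta.
\]
The event $\mathrm{Reg}(\tau,b)$ is $\Jc$-measurable. By Lemma~\ref{lem:atoms} and \eqref{eq:invisible}, it holds for both $\omega$ and $\omega_J$, except with probability $3\delta$. Write $q_y$ and $q'_y$ for $q^{\tau,b}_y$ in $\omega$ and $\omega_J$, respectively. Then
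\[
\beta^\sharp(y)=\int q_y(z)\beta_\tau(z)e^{\theta\Gamma(z-X_\tau)}dz,\qquad\beta_\tau(z)=\beta\,\frac{q'_{X_b}(z)}{q_{X_b}(z)}.
\]
Splitting the integral at $|z-X_\tau|=1$, we obtain
\[
G^\sharp\le\beta\kappa^{-3}V+M\beta e^{\theta\Gamma_1},\qquad\beta^\sharp(X_b)\ge\beta\kappa V.
\]
By \eqref{eq:theta},
\begin{equation}\label{eq:bump}
eG_1\cdots G_J\le G^\sharp\le(\kappa^{-4}+1)\beta^\sharp(X_b).
\end{equation}

\smallskip
{\it Step 5: conclusion.} With probability at least $1/7-15\delta-o(1)>1/10$, the events of Steps 2--4 all occur and, by (a), $\nu_{i-1}(t)=\nu(t)$. Then \eqref{eq:rratio} and \eqref{eq:bump} imply \eqref{eq:accept}. Also, \eqref{eq:hits} and \eqref{eq:bump} give $\log G^\sharp\ge2^{\nu_{i-1}(t)+1}-1$. An event of probability at least $1/10$ has conditional probability at least $1/20$ on a set of probability at least $1/20$. Thus $p_i\ge1/20$, and this contradiction proves the lemma. \qed

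\section{Very Strong Disorder}\label{sec:vsd}

We prove Theorem~\ref{thm:vsd} by the coarse graining and change of measure method of \cite{CV06,Lac10}. Tile $\R^d$ by cubes $Q_z$, $z\in\Z^d$, of side $\sqrt n$. For a probability measure $\nu$ on $Q_0$, put
\[
W(\nu,S)=e^{-n\lambda}\int\nu(dx)\,e^{F_0(x)}\int_SZ^{0,n}_{x,y}\,dy,\qquad\varepsilon_n=\sup_\nu\E W(\nu,\R^d)^{1/2}.
\]
Split paths according to the cubes visited at multiples of $n$, and condition successively on the past. This gives
\[
\E\big(e^{F_0(0)-jn\lambda}Z^{jn}\big)^{1/2}\le\Big(\sum_z\sup_\nu\E W(\nu,Q_z)^{1/2}\Big)^j\le\Big(\sum_z\min\{\varepsilon_n,Ce^{-c|z|^2}\}\Big)^j,
\]
where $c,C$ depend only on $d$. Hence $p<\lambda$ as soon as some $\varepsilon_n$ is below a positive threshold depending only on $d$.

For the covariance $\beta^2\Gamma$, Gaussian concentration of $\max_{Q_0}F_0$ gives
\[
\varepsilon_1\le\exp\big(C\beta+\beta^2\Gamma(0)/8-\beta^2\Gamma(0)/4\big),
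\]
which tends to $0$ as $\beta\to\infty$. This proves the second claim.

Now let $d\le2$, and write $W=W(\nu,\R^d)$. For any event $E$, the Cauchy--Schwarz inequality gives
\[
\E W^{1/2}\le\Prb(E)^{1/2}+\tilde\Prb(E^c)^{1/2},\qquad d\tilde\Prb=W\,d\Prb.
\]
The measure $\tilde\Prb$ is obtained by adding $\Gamma(\cdot-X_k)$ to $F_k$ for $0\le k<n$, where $X$ is an independent Gaussian walk started from $\nu$. Fix $A$ and $m$, let $S$ be the ball of radius $A\sqrt n$, and put
\[
Y=\sum_{\substack{0\le k<l<n\\ l-k\le m}}\int_{S\times S}g_{l-k}(y-x)F_k(x)F_l(y)\,dx\,dy,\qquad H_m=\sum_{u=1}^mu^{-d/2}.
\]
Under $\Prb$, $Y$ is centered, with variance at most $Cn|S|H_m\le CA^dn^2H_m$.

The shift adds two terms to $Y$. One is linear in $F$ and has variance at most $Cm^2n$. The other equals $\sum_{k,l}(\Gamma*\Gamma*g_{l-k})(X_l-X_k)$, unless $\max_k|X_k|>A\sqrt n-\rho$, which has probability at most $CA^{-2}$. By the law of large numbers, this sum divided by $n$ converges to
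\[
\sum_{u=1}^m(\Gamma*\Gamma*g_{2u})(0)\ge3c_1H_m,
\]
where $c_1>0$ does not depend on $m$. Taking $E=\{Y\ge c_1nH_m\}$, we obtain, uniformly in $\nu$,
\[
\limsup_{n\to\infty}\big(\Prb(E)+\tilde\Prb(E^c)\big)\le CA^d/H_m+CA^{-2}.
\]
Since $H_m\to\infty$ for $d\le2$, it follows that $\varepsilon_n\to0$. \qed

\begin{thebibliography}{BGHH22}

\bibitem[Ale23]{Ale23} K.~S. Alexander, Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension, {\it Electron. J. Probab.} 28 (2023).

\bibitem[ADH15]{ADH15} A.~Auffinger, M.~Damron, and J.~Hanson, Rate of convergence of the mean for sub-additive ergodic sequences, {\it Adv. Math.} 285 (2015).

\bibitem[ADH17]{ADH17} A.~Auffinger, M.~Damron, and J.~Hanson, {\it 50 Years of First-Passage Percolation}, Amer. Math. Soc., 2017.

\bibitem[BD22]{BD22} Y.~Bakhtin and D.~Dow, Joint localization of directed polymers, arXiv:2211.05916.

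\bibitem[BK18]{BK18} Y.~Bakhtin and K.~Khanin, On global solutions of the random Hamilton--Jacobi equations and the KPZ problem, {\it Nonlinearity} 31 (2018).

\bibitem[BL19]{BL19} Y.~Bakhtin and L.~Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, {\it Comm. Pure Appl. Math.} 72 (2019).

\bibitem[BS20]{BS20} Y.~Bakhtin and D.~Seo, Localization of directed polymers in continuous space, {\it Electron. J. Probab.} 25 (2020).

\bibitem[BBS20]{BBS20} M.~Bal\'azs, O.~Busani, and T.~Sepp\"al\"ainen, Non-existence of bi-infinite geodesics in the exponential corner growth model, {\it Forum Math. Sigma} 8 (2020).

\bibitem[BGHH22]{BGHH22} R.~Basu, S.~Ganguly, A.~Hammond, and M.~Hegde, Interlacing and scaling exponents for the geodesic watermelon in last passage percolation, {\it Comm. Math. Phys.} 393 (2022).

\bibitem[BHS22]{BHS22} R.~Basu, C.~Hoffman, and A.~Sly, Nonexistence of bigeodesics in planar exponential last passage percolation, {\it Comm. Math. Phys.} 389 (2022).

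\bibitem[BC20]{BC20} E.~Bates and S.~Chatterjee, The endpoint distribution of directed polymers, {\it Ann. Probab.} 48 (2020).

\bibitem[BDKY15]{BDKY15} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin, Disorder, entropy and harmonic functions, {\it Ann. Probab.} 43 (2015).

\bibitem[BS22]{BS22} O.~Busani and T.~Sepp\"al\"ainen, Non-existence of bi-infinite polymers, {\it Electron. J. Probab.} 27 (2022).

\bibitem[Che23]{Che23} W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, arXiv:2311.08351.

\bibitem[CSY03]{CSY03} F.~Comets, T.~Shiga, and N.~Yoshida, Directed polymers in a random environment: path localization and strong disorder, {\it Bernoulli} 9 (2003).

\bibitem[CV06]{CV06} F.~Comets and V.~Vargas, Majorizing multiplicative cascades for directed polymers in random media, {\it ALEA} 2 (2006).

\bibitem[EKMS00]{EKMS00} W.~E, K.~Khanin, A.~Mazel, and Ya.~Sinai, Invariant measures for Burgers equation with stochastic forcing, {\it Ann. of Math.} 151 (2000).

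\bibitem[GT01]{GT01} S.~A. Goreinov and E.~E. Tyrtyshnikov, The maximal-volume concept in approximation by low-rank matrices, {\it Contemp. Math.} 280 (2001).

\bibitem[JR20]{JR20} C.~Janjigian and F.~Rassoul-Agha, Busemann functions and Gibbs measures in directed polymer models on $\Z^2$, {\it Ann. Probab.} 48 (2020).

\bibitem[Kah85]{Kah85} J.-P. Kahane, Sur le chaos multiplicatif, {\it Ann. Sci. Math. Qu\'ebec} 9 (1985).

\bibitem[KM59]{KM59} S.~Karlin and J.~McGregor, Coincidence probabilities, {\it Pacific J. Math.} 9 (1959).

\bibitem[Kes86]{Kes86} H.~Kesten, Aspects of first passage percolation, in {\it Lecture Notes in Math.} 1180, Springer, 1986.

\bibitem[Lac10]{Lac10} H.~Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, {\it Comm. Math. Phys.} 294 (2010).

\bibitem[LN96]{LN96} C.~Licea and C.~M. Newman, Geodesics in two-dimensional first-passage percolation, {\it Ann. Probab.} 24 (1996).

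\bibitem[OAI26]{OAI26} OpenAI, No bigeodesics in planar first-passage percolation, preprint, September 2026, github.com/openai/math.

\end{thebibliography}

\end{document}
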